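\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ca}{\mathfrak{C}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\begin{document}

\title[Vanishing entropy at bounded diameter]{Vanishing entropy at bounded diameter\\ for acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We construct, in every dimension $d\ge4$, a closed manifold $X$ whose fundamental group has exponential growth and which carries Riemannian metrics of diameter $1$ and arbitrarily small volume entropy. This answers in the negative the geometric form of Gromov's question on uniform exponential growth. The group $\pi_1(X)$ can be taken to be Thompson's group $V$, or an acylindrically hyperbolic group containing any prescribed finitely presented group. The proof rests on a method for lowering the entropy of a group while keeping its relators of length at most $3$. We deduce that there exist finitely presented, acylindrically hyperbolic groups of non-uniform exponential growth, and that the finiteness theorems for manifolds with bounded entropy and diameter do not extend from acylindrical splittings to acylindrically hyperbolic groups.

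\tableofcontents

\section*{Introduction}

This paper is about the constraints that upper bounds on entropy and diameter put on the fundamental group of a manifold. The {\em entropy} of a group $G$ marked by a finite generating set $S$ is
$$\Ent(G,S)=\lim_{r\to\infty}\frac1r\log|S^r|,$$
where $S^r$ is the ball of radius $r$ for the word metric. The entropy $\Ent(X)$ of a closed Riemannian manifold $X$ is the exponential growth rate of an orbit of $\pi_1(X)$ in the universal covering $\widetilde X$. It is positive exactly when $\pi_1(X)$ has exponential growth, and the product $\Ent(X)\diam(X)$ is scale invariant. We say that $(G,S)$ is {\em $\ell$-presented} if it has a complete set of relators of length at most $\ell$.

The two entropies are linked by a classical argument (see \cite[Ch.~5]{GLP} and \cite{Se}). The loops of length at most $2\diam(X)$ at a base point give a generating set $S$ such that
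\begin{equation}\label{eqgromov}
(\pi_1(X),S)\ \mbox{ is $3$-presented},\qquad \Ent(\pi_1(X),S)\le 2\,\Ent(X)\diam(X).
\end{equation}
Hence $\Ent\cdot\diam$ stays away from zero, over all metrics on $X$, as soon as $\pi_1(X)$ has {\em uniform} exponential growth, that is $\inf_S\Ent(\pi_1(X),S)>0$. Gromov asked in \cite{GLP} whether exponential growth is always uniform. Wilson \cite{Wi} found finitely generated counterexamples, and Sauer and Schesler \cite{SS} recently showed that Thompson's group $V$ is a finitely presented one.

These results leave open the geometric question behind (\ref{eqgromov}): {\em if $\pi_1(X)$ has exponential growth, is $\Ent\cdot\diam$ bounded away from zero on $X$?} Indeed, by (\ref{eqgromov}), a counterexample requires generating sets which have small entropy and short relators at the same time. Our first result provides them.

\begin{thmintro}[Short relators and small entropy]\label{thmgroups}
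Every finitely presented group embeds in a finitely presented, acylindrically hyperbolic group $\Gamma$ having a sequence of finite generating sets $S_N$ such that
$$(\Gamma,S_N)\ \mbox{ is $3$-presented for all }N,\qquad \lim_{N\to\infty}\Ent(\Gamma,S_N)=0.$$
Thompson's group $V$ also has such a sequence of generating sets.
\end{thmintro}

\begin{rmk}
There are finitely many $3$-presented marked groups with a given number of generators, and the entropies above are positive. So $|S_N|\to\infty$.
\end{rmk}

The theorem should be compared with the Entropy-Cardinality inequality of Cerocchi and Sambusetti \cite{CS}, which was the starting point of this work. They prove that, in a group acting non-elementarily and $k$-acylindrically on a {\em tree}, $|S|$ is bounded in terms of $k$ and $\Ent(G,S)$. By Theorem \ref{thmgroups}, this fails if the tree is replaced by a general hyperbolic space, even for one fixed group and for generating sets with relators of length $3$.

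The closest earlier work is \cite{SS}. We take from it the idea of generating a group by permutations of many blocks together with elements of small support, and of using the fact that $V$ does not depend on the number of blocks. The reason for slow growth is different. In \cite{SS} it comes from Grigorchuk's group, which is not finitely presented, through the inverted orbit estimates of Bartholdi and Erschler \cite{BE}.

Our mechanism is elementary. We put a copy of a group $H$ at each point of a grid of side $N$, and take as generators the swaps of adjacent copies. Each generator of $H$ is made available only in one connected region of the grid. The regions of the letters of a relator meet, which keeps the relators short. On the other hand, the generators available near any given point span a virtually abelian group. So a copy of $H$ has to travel a distance of about $N$ in order to produce about $\log N$ bits of information, and the entropy is $O(\frac{\log N}{N})$. Presentations by transpositions along the edges of a graph, which suggested the grid, were studied by Rowen, Teicher and Vishne \cite{RTV}.

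\vspace{1mm}
The second part of the paper turns these presentations into Riemannian metrics, and answers the geometric question.

\begin{thmintro}[Vanishing entropy at bounded diameter]\label{thmmanifolds}
Let $d\ge4$, and let $\Gamma$ be $V$ or any of the groups given by Theorem \ref{thmgroups}. There exist a closed smooth $d$-manifold $X$ with $\pi_1(X)\cong\Gamma$ and Riemannian metrics $g_N$ on $X$ such that
$$\diam(X,g_N)=1,\qquad \Ent(X,g_N)>0,\qquad \lim_{N\to\infty}\Ent(X,g_N)=0.$$
\end{thmintro}

The bound on $d$ is sharp, because in dimension at most $3$ a fundamental group of exponential growth has uniform exponential growth \cite{DC}. As far as we know, no sequence of closed manifolds with $\Ent\cdot\diam$ positive and tending to zero was previously available, even with varying fundamental groups. We now describe some consequences.

\vspace{2mm}
{\bf A. Non-uniform exponential growth.}

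\noindent Bartholdi and Erschler \cite{BE2} embedded every countable group in a group of non-uniform exponential growth. Sauer and Schesler \cite{SS} produced an acylindrically hyperbolic group of non-uniform exponential growth, as a common quotient of infinitely many groups. Neither result provides a finite presentation. Theorem \ref{thmgroups} gives at once:

\begin{corintro}\label{corgrowth}
Every finitely presented group embeds in a finitely presented, acylindrically hyperbolic group of non-uniform exponential growth.
\end{corintro}

{\bf B. Finiteness under entropy and diameter bounds.}

\noindent A guiding idea of \cite{CS} is that an upper bound on the entropy can replace a lower bound on the Ricci curvature in finiteness theorems. This is carried out in \cite{CS} for groups with $k$-acylindrical splittings, and in \cite{BCGS} for torsion-free groups acting on $\delta$-hyperbolic spaces. The non-elementary groups of both kinds are acylindrically hyperbolic in the sense of \cite{Os}. Let $\mathscr M^d(E,D)$ be the class of closed $d$-manifolds admitting a metric with $\Ent\le E$ and $\diam\le D$.

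\begin{corintro}\label{corfinite}
For every $d\ge4$ and $b\ge1$ there is a closed $d$-manifold, with first Betti number $b$ and acylindrically hyperbolic fundamental group, which belongs to $\mathscr M^d(E,D)$ for all $E,D>0$.
\end{corintro}

\noindent All our groups have torsion, so our manifolds are not aspherical. In particular, they have no bearing on the question raised in \cite{CS} about negatively curved manifolds.

\vspace{2mm}
{\bf C. Absence of a gap for linear groups.}

\noindent A closed $d$-manifold with $\operatorname{Ricci}\ge-(d-1)$ and diameter less than some $\varepsilon(d)>0$ has virtually nilpotent fundamental group, see \cite{KW}. By Theorem \ref{thmmanifolds}, this is false under the weaker assumption $\Ent\le d-1$. It fails even for very familiar groups.

\begin{corintro}\label{corlinear}
For every $d\ge4$ and $\varepsilon>0$ there is a closed Riemannian $d$-manifold $X$ with $0<\Ent(X)\diam(X)<\varepsilon$ such that $\pi_1(X)$ has a subgroup of finite index which is a direct product of free groups.
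\end{corintro}

{\bf D. Bottom of the spectrum.}

\noindent Brooks \cite{Br1,Br2} proved that the bottom of the spectrum of the Laplacian satisfies $\lambda_0(\widetilde X)\le\frac14\Ent(X)^2$, and that it vanishes if and only if $\pi_1(X)$ is amenable. Theorem \ref{thmmanifolds} therefore implies:

\begin{corintro}
For every $d\ge4$ there is a closed $d$-manifold $X$ on which $\lambda_0(\widetilde X)\diam(X)^2$ is positive for every metric, but has infimum zero.
\end{corintro}

\section{Groups with short relators and small entropy}\label{partI}

{\small\em
\noindent In this part we define circuit groups (\S\ref{sscircuit}) and give them generating sets spread over a grid (\S\ref{ssgrid}). We then bound the length of the relators (\S\ref{ssrelators}) and the entropy (\S\ref{ssentropy}).\par}

\subsection{Tame presentations and circuit groups}\label{sscircuit}${}$

\noindent Groups act on the left. We write $[k]=\{1,\dots,k\}$ and $\Sym(k)=\Sym([k])$.

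\begin{defn}
A finite presentation $\langle\Sigma\,|\,R\rangle$ of a group $H$ is {\em tame} if, for every relator in $R$, the generators occurring in it generate a virtually abelian subgroup of $H$.

A {\em tame triple} $(H,H_0,k)$ consists of a group $H$ containing $\Sym(k)$ and of a subgroup $H_0\le H$, together with a tame presentation $\langle\Sigma\,|\,R\rangle$ of $H$ such that $\Sigma$ contains $\Sym(k)$ and a generating set $\Sigma_0$ of $H_0$.
\end{defn}

Fix a tame triple and a finite set $\Lambda$. Put $\Omega=\Lambda\times[k]$ and $\Omega_x=\{x\}\times[k]$. In the wreath product $H\wr\Sym(\Lambda)=H^\Lambda\rtimes\Sym(\Lambda)$, we denote by $h^x$ the copy of $h\in H$ in the coordinate $x$, so that $\pi h^x\pi^{-1}=h^{\pi(x)}$. The subgroup $\Sym(k)\wr\Sym(\Lambda)$ is also, in a natural way, a subgroup of $\Sym(\Omega)$. For $y\ne z$ in $\Lambda$, let $\tau^{yz}\in\Sym(\Omega)$ be the transposition of $(y,k)$ and $(z,k)$.

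\begin{defn}
The {\em circuit group} $P(\Lambda)$ is the quotient of the amalgamated product
$$\big(H\wr\Sym(\Lambda)\big)\ast_{\Sym(k)\wr\Sym(\Lambda)}\Sym(\Omega)$$
by the relations
\begin{equation}\label{eqcomm}
[h^x,\tau^{yz}]=1\qquad\mbox{whenever }x\notin\{y,z\}\mbox{ or }h\in H_0 .
\end{equation}
\end{defn}

We use the same symbols for elements of the two factors and for their images in $P(\Lambda)$. For $B\subset\Lambda$, the group $\Sym(B\times[k])$ is generated by the $\Sym(k)^y$ and the $\tau^{yz}$ with $y,z\in B$. It follows that
\begin{equation}\label{eqsupport}
H^x\ \mbox{ commutes with }\ \Sym(\Omega\setminus\Omega_x)\ \mbox{ in }P(\Lambda).
\end{equation}

\begin{thm}\label{thmcircuit}
For every tame triple there exist constants $m,\ell,C$ with the following property. For all $N\ge4$, the group $P=P(\{0,\dots,N\}^m)$ has a finite generating set $S$ such that $(P,S)$ is $\ell$-presented and
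$$\Ent(P,S)\le C\,\frac{\log N}{N}.$$
\end{thm}

This is the combination of Propositions \ref{proprelators} and \ref{propentropy} below. In the rest of this part, {\em bounded} means bounded in terms of the tame triple, independently of $N$.

\subsection{Generating sets spread over a grid}\label{ssgrid}${}$

\noindent Let $T=\Sigma\sqcup\{\tau\}$, where $\tau$ is a new symbol. We call its elements {\em types}, and set $m=|T|\ge2$. Let $\mathcal J$ be the family consisting of the following subsets of $T$:
\begin{itemize}
\item[(a)] the singletons of $\Sigma$ and, for each relator in $R$, the set of generators occurring in it;
\item[(b)] the sets $\{\tau,h\}$, for $h\in\Sigma_0$;
\item[(c)] the set $\{\tau\}\cup\Sym(k)$.
\end{itemize}
These sets cover $T$, and the group $H_J=\langle J\setminus\{\tau\}\rangle\le H$ is virtually abelian for every $J\in\mathcal J$.

Let $\Lambda=\{0,\dots,N\}^T$, with the distance $\max_i|x_i-y_i|$. Two points are {\em adjacent} if they are at distance $1$. The resulting graph is connected, and remains so after removing any two vertices. For $x\in\Lambda$ put $\supp(x)=\{i\in T\,|\,x_i\neq0\}$. We define the {\em region} of the type $i$ as
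$$A_i=\{x\in\Lambda\;|\;x_i=N,\ \mbox{and }\supp(x)\subset J\mbox{ for some }J\in\mathcal J\}.$$

\begin{lem}\label{lemregions}${}$
\begin{itemize}
\item[(i)] Each $A_i$ is non-empty and connected.
\item[(ii)] For each $J\in\mathcal J$ there is a point $c_J\in\bigcap_{i\in J}A_i$.
\item[(iii)] If $B\subset\Lambda$ has diameter less than $N$, then the types whose regions meet $B$ are all contained in one member of $\mathcal J$.
\end{itemize}
\end{lem}

\begin{proof}
The region $A_i$ contains the point whose only non-zero coordinate is $x_i=N$. Any point of $A_i$ is joined to this one, within $A_i$, by decreasing the other coordinates. This gives (i). For (ii), take the point with coordinates $N$ on $J$ and $0$ elsewhere. For (iii), let $x\in A_i\cap B$, with $\supp(x)\subset J\in\mathcal J$. If $y\in A_j\cap B$ then $x_j>y_j-N=0$, so $j\in J$.
\end{proof}

We let $S$ be the following set of letters, each representing an element of $P=P(\Lambda)$:
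\begin{itemize}
\item the {\em swaps} $\sigma_{xy}$, for $x,y$ adjacent, representing $(x\;y)\in\Sym(\Lambda)$;
\item the letters $h_x$ of type $h$, for $h\in\Sigma$ and $x\in A_h$, representing $h^x$;
\item the letters $\tau_{xy}$ of type $\tau$, for $x\in A_\tau$ and $y$ adjacent to $x$, representing $\tau^{xy}$.
\end{itemize}
The swaps generate $\Sym(\Lambda)$ and the regions are non-empty, so $S$ generates $P$.

\subsection{Bounding the length of the relators}\label{ssrelators}

\begin{prop}\label{proprelators}
$(P,S)$ is $\ell$-presented, for some $\ell$ independent of $N$.
\end{prop}

\begin{proof}
Let $\widetilde P$ be the group with generators $S$ whose relators are all the words of length at most $\ell$ that are trivial in $P$. Below we use finitely many kinds of identities which are true in $P$ and have bounded length. We take $\ell$ larger than these lengths, so that the identities hold in $\widetilde P$. We shall construct an inverse to the projection $\widetilde P\to P$.

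\vspace{1mm}
(1) {\em Lifting $\Sym(\Lambda)$.}
The grid $\{0,\dots,N\}^m$ has a Hamiltonian path, defined by induction on $m$: it runs through the layers $\{0,\dots,N\}^{m-1}\times\{i\}$ in order, following the path of dimension $m-1$ alternately forwards and backwards. The swaps along this path satisfy in $\widetilde P$ the Coxeter relations of $\Sym(\Lambda)$, which have length at most $6$. This yields a homomorphism $\Sym(\Lambda)\to\widetilde P$, $\pi\mapsto\tilde\pi$.

Call an edge $xy$ {\em good} if $\sigma_{xy}$ is the image of $(x\;y)$. If $x,y,z$ are pairwise adjacent then $\sigma_{xz}=\sigma_{xy}\sigma_{yz}\sigma_{xy}$. So if two sides of a triangle are good, the third one is good too. We check, by induction on $m$, that this rule and the goodness of the path force all edges to be good. The case $m=1$ is clear. By induction, the edges inside each layer are good. Between two consecutive layers, the path provides a good edge from some $(u,i)$ to $(u,i+1)$. If $v$ is adjacent to $u$, the rule shows that the edge from $(u,i)$ to $(v,i+1)$ is good, and then that the edge from $(v,i)$ to $(v,i+1)$ is good. As layers are connected, all the edges between them are good.

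\vspace{1mm}
(2) {\em Lifting $H\wr\Sym(\Lambda)$.}
A letter $h_x$ commutes in $\widetilde P$ with the swaps not involving $x$. Since $\Lambda\setminus\{x\}$ is connected, it commutes with $\tilde\pi$ whenever $\pi(x)=x$. Hence, for $y\in\Lambda$, the element
$$\tilde h^y=\tilde\pi\,h_x\,\tilde\pi^{-1},\qquad\mbox{where }\pi(x)=y,$$
does not depend on $\pi$. Nor does it depend on $x\in A_h$, because $A_h$ is connected and $\sigma_{xx'}h_x\sigma_{xx'}=h_{x'}$ for adjacent $x,x'\in A_h$.

Let $r\in R$, and let $J$ be the set of generators occurring in $r$. The letters $h_{c_J}$, for $h\in J$, satisfy $r$ in $\widetilde P$. By conjugation, so do the $\tilde h^y$, for each $y$.

Next, given $h,g\in\Sigma$, choose $x\in A_h$ and a point $x'\neq x$ at distance at most $1$ from $A_g$. The identity $[\tilde h^x,\tilde g^{x'}]=1$ can be written with at most $8$ letters. By conjugation, $[\tilde h^y,\tilde g^z]=1$ for all $y\neq z$. We thus obtain a homomorphism $H\wr\Sym(\Lambda)\to\widetilde P$.

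\vspace{1mm}
(3) {\em Lifting $\Sym(\Omega)$.}
Let $\tau_{xy}$ be a letter. Since $\Lambda\setminus\{x,y\}$ is connected, we see as in (2) that
$$\tilde\tau^{uv}=\tilde\pi\,\tau_{xy}\,\tilde\pi^{-1},\qquad\mbox{where }\pi(x)=u,\ \pi(y)=v,$$
does not depend on $\pi$. If $\tau_{x'y'}$ is another letter, with $x'$ equal or adjacent to $x$, then a product of boundedly many swaps sends $(x,y)$ to $(x',y')$. This product conjugates $\tau_{xy}$ to $\tau_{x'y'}$ in $P$, hence in $\widetilde P$. As $A_\tau$ is connected, $\tilde\tau^{uv}$ does not depend on the chosen letter.

Let $J=\{\tau\}\cup\Sym(k)$, and let $B$ consist of $c_J$ and three other points, all pairwise adjacent. The group $\Sym(B\times[k])$ is generated by the elements $(u\;v)$, $\tau^{uv}$ and $h^u$, with $u,v\in B$ and $h\in\Sym(k)$, and it has a finite presentation on these generators which is independent of $N$. Their lifts, defined above, are words of bounded length in $S$. Therefore they define a homomorphism $\varphi_B:\Sym(B\times[k])\to\widetilde P$. By conjugation, the same is true for {\em every} set $B\subset\Lambda$ of four points.

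Any two of these homomorphisms $\varphi_B,\varphi_{B'}$ agree on the generators of $\Sym((B\cap B')\times[k])$. Moreover, $\Sym(\Omega)$ has a presentation on the set of all transpositions in which each relation involves at most four points of $\Omega$. So the $\varphi_B$ combine into a homomorphism $\Sym(\Omega)\to\widetilde P$. By construction, it agrees with the one from (2) on $\Sym(k)\wr\Sym(\Lambda)$.

\vspace{1mm}
(4) {\em The relations (\ref{eqcomm}).}
For $h\in\Sigma$, choose letters $h_x$ and $\tau_{yz}$ with $\supp(x)=\{h\}$ and $\supp(y)=\{\tau\}$. Then $x\notin\{y,z\}$, so these letters commute. By conjugation, $[\tilde h^x,\tilde\tau^{yz}]=1$ for all distinct $x,y,z$. For $h\in\Sigma_0$ and $c=c_{\{\tau,h\}}$, the letters $h_c$ and $\tau_{cy}$ commute. So $\tilde h^x$ commutes with $\tilde\tau^{xy}=\tilde\tau^{yx}$ for all $x\ne y$.

\vspace{1mm}
We have constructed a homomorphism $P\to\widetilde P$ which sends the element represented by each letter of $S$ to that letter. It is the required inverse.
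\end{proof}

\subsection{Bounding the entropy}\label{ssentropy}

\begin{prop}\label{propentropy}
$\Ent(P,S)\le C\frac{\log N}{N}$, for some $C$ independent of $N$.
\end{prop}

\begin{proof}
Let $w=s_1\cdots s_r$ be a word in $S^{\pm1}$, and let $\pi_i\in\Sym(\Lambda)$ be the product of the swaps among $s_1,\dots,s_i$. We think of the elements $a\in\Lambda$ as {\em tokens}, the token $a$ being at the position $\pi_i^{-1}(a)$ at time $i$. Each swap moves exactly two tokens, by one step. Pushing all the swaps to the right, we get
\begin{equation}\label{eqtokens}
w=\Big(\prod_{s_i\ \mathrm{not\ a\ swap}}\pi_is_i\pi_i^{-1}\Big)\cdot\pi_r .
\end{equation}
The factor with index $i$ has the form $(h^a)^{\pm1}$ or $\tau^{ab}$, and we say that it {\em touches} the token $a$, or the tokens $a$ and $b$. At time $i$, a token touched by this factor is within distance $1$ of the region of the type of $s_i$.

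For each token, divide the time into consecutive intervals, its {\em epochs}, starting a new epoch after every $N-3$ moves of that token. The total number of epochs of all tokens is at most
$$M=|\Lambda|+\Big\lfloor\frac{2r}{N-3}\Big\rfloor .$$
The $1$-neighbourhood of the set of positions of a token $a$ during one epoch has diameter at most $N-1$. By Lemma \ref{lemregions}(iii), the factors touching $a$ during this epoch have their types in a single $J\in\mathcal J$. There are three cases, according to the list in \S\ref{ssgrid}.

In case (a), all these factors lie in $(H_J)^a$. They commute with the other factors of (\ref{eqtokens}) occurring during the epoch, since those do not touch $a$.

In case (b), the factors touching $a$ are transpositions $\tau^{ab}$ or elements of $(H_J)^a\subset(H_0)^a$. By (\ref{eqcomm}), the latter commute with all the $\tau^{yz}$, and they commute with the factors not touching $a$.

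In case (c), all the factors touching $a$ lie in $\Sym(\Omega)$.

In the first two cases we gather the factors of the form $(h^a)^{\pm1}$ into a single factor $p^a$, with $p\in H_J$, at the place of the first of them. This place belongs to the epoch, so the commutations just described remain valid for the other epochs, and we can treat all epochs in turn. Afterwards, (\ref{eqtokens}) is a product of elements of $\Sym(\Omega)$ and of at most $M$ gathered factors.

Fix $o\in\Lambda$. Pushing the permutations to the right, and inserting trivial factors if necessary, we obtain
\begin{equation}\label{eqnormal}
w=\Big(\prod_{j=1}^M\phi_j\,p_j^{\,o}\,\phi_j^{-1}\Big)\cdot\phi,\qquad \phi,\phi_j\in\Sym(\Omega),\quad p_j\in H_{J_j},\quad\sum_{j=1}^M|p_j|_{J_j}\le r,
\end{equation}
where $|\cdot|_J$ is the word length of $H_J$ relative to $J\setminus\{\tau\}$. By (\ref{eqsupport}), the $j$-th factor depends only on $p_j$ and on the restriction of $\phi_j$ to $\Omega_o$. There are at most $|\Omega|^k$ such restrictions.

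For $0<s\le1$ set
$$Z(s)=\sum_{J\in\mathcal J}\ \sum_{p\in H_J}e^{-s|p|_J}.$$
The groups $H_J$ have polynomial growth, so $Z(s)\le C_0s^{-q}$, with $C_0$ and $q$ independent of $N$. The number of sequences $(J_j,p_j)_{j\le M}$ with $\sum_j|p_j|_{J_j}\le r$ is at most $e^{sr}Z(s)^M$. Every element of $S^r$ has the form (\ref{eqnormal}), so
$$|S^r|\le|\Omega|!\cdot e^{sr}\cdot\big(|\Omega|^kZ(s)\big)^M .$$
Letting $r\to\infty$ with $N$ fixed, we find
$$\Ent(P,S)\le s+\frac{2}{N-3}\log\big(|\Omega|^kZ(s)\big).$$
Since $|\Omega|=k(N+1)^m$, the choice $s=1/N$ concludes the proof.
\end{proof}

\section{Applications}

\subsection{From presentations to Riemannian metrics}${}$

\noindent We first prove a converse to (\ref{eqgromov}). A continuous surjection is {\em monotone} if its fibres are connected. We use the following theorem of Walsh \cite{Wa}: {\em a map from a closed, connected PL manifold of dimension at least $3$ to a compact, connected polyhedron is homotopic to a monotone surjection, provided that it is surjective on fundamental groups.} The idea of building Riemannian metrics from monotone maps is due to Ferry and Okun \cite{FO}.

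\begin{prop}\label{propmetric}
Let $\Gamma$ be a finitely presented group and $d\ge4$. There is a closed smooth $d$-manifold $X$ with $\pi_1(X)\cong\Gamma$ and the following property. Whenever $(\Gamma,S)$ is $\ell$-presented, $X$ has a Riemannian metric $g$ such that
$$\diam(X,g)\le9,\qquad\Ent(X,g)\le\ell\cdot\Ent(\Gamma,S).$$
\end{prop}

\begin{proof}
Embed in $\R^{d+1}$ a finite $2$-complex $K_0$ with fundamental group $\Gamma$, and let $X$ be the boundary of a smooth regular neighbourhood of $K_0$. As $K_0$ has codimension at least $3$, the projection $X\to K_0$ induces an isomorphism on $\pi_1$.

\vspace{1mm}
(1) {\em A connected domain with controlled overlaps.}
Let $K$ be the $2$-complex of a finite presentation of $\Gamma$ on $S$ with relators of length at most $\ell$. Since $K_0$ has dimension $2$, there is a map $K_0\to K$ inducing the identity of $\Gamma$. By Walsh's theorem, the composition $X\to K$ is homotopic to a monotone surjection $f$. Its lift $\tilde f:\widetilde X\to\widetilde K$ is equivariant, proper and monotone, because $f$ induces an isomorphism on $\pi_1$. In particular, preimages of connected sets under $\tilde f$ are connected.

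Let $U\subset\widetilde K$ be the union of the open cells whose closure contains the vertex $1$, and set $W=\tilde f^{-1}(U)$. Then $W$ is open and connected, its translates cover $\widetilde X$, and
\begin{equation}\label{eqoverlap}
\gamma W\cap\gamma'W\ne\varnothing\quad\Longrightarrow\quad|\gamma^{-1}\gamma'|_S\le\ell .
\end{equation}

(2) {\em The metric.}
Choose a metric $g_0$ on $X$. By cocompactness, after rescaling $g_0$, every path of $g_0$-length at most $1$ in $\widetilde X$ lies in a translate of $W$. Let $F\subset X$ be a finite, $1$-dense subset. The set $W$ is connected and projects onto $X$. So, by general position, there is a smoothly embedded arc in $X$ which contains $F$ and has a lift in $W$. A thin neighbourhood of this arc is a smooth closed ball $B\supset F$ which has a lift in $W$.

Choose a collar $\partial B\times[0,1]\subset B$ whose segments $\{z\}\times[0,1]$ have $g_0$-length at most $1$, and let $B'$ be the closure of its complement in $B$. Let $h:X\to[0,2]$ be a smooth function equal to $0$ on $B'$, equal to $2$ outside $B$, and monotone along these segments. Let $\psi:X\to(0,1]$ be a smooth function, equal to $1$ outside $B'$, such that $(B',\psi g_0)$ has diameter at most $1$. (It suffices to take $\psi$ very small on $B'$, except in a very thin collar of $\partial B'$.) We define
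$$g=\psi\,g_0+dh^2 .$$
Outside $B$ we have $g=g_0$, so every point is within $g$-distance $1$ of $B$. The segments of the collar have $g$-length at most $3$. Hence every point is within distance $4$ of $B'$, and $\diam(X,g)\le9$.

\vspace{1mm}
(3) {\em The entropy.}
Let $c$ be a path in $X$ of $g$-length at most $1$. If $c$ meets $B'$, then $h\le1$ along $c$, so $c\subset B$. Otherwise $g\ge g_0$ along $c$, so $c$ has $g_0$-length at most $1$. In both cases, each lift of $c$ lies in a translate of $W$.

Now let $x\in W$, and assume that $d_g(x,\gamma x)\le r$ for some integer $r\ge1$. Cutting a geodesic into $r$ pieces of length at most $1$, we deduce from (\ref{eqoverlap}) that $|\gamma|_S\le\ell(r+1)$. This gives the bound on $\Ent(X,g)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corlinear}]
Let $H$ be the free group of rank $2$, with $H_0=1$ and $k=1$. This is a tame triple. The relations (\ref{eqcomm}) already hold in the wreath product, so $P(\Lambda)=H\wr\Sym(\Lambda)$. This group has exponential growth and contains $H^\Lambda$ with finite index. Theorem \ref{thmcircuit} and Proposition \ref{propmetric} give the result.
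\end{proof}

\subsection{Thompson's group and its extensions by graph products}\label{ssV}${}$

\noindent To keep the manifold fixed, we need tame triples whose circuit groups do not depend on $\Lambda$.

Let $\Ca=\{0,1\}^{\mathbb N}$. For a finite binary word $\alpha$, let $e_\alpha:\Ca\to\alpha\Ca$ be the map $\xi\mapsto\alpha\xi$. We write $\alpha\perp\beta$ when the cylinders $\alpha\Ca$ and $\beta\Ca$ are disjoint. A {\em prefix map} is a homeomorphism between clopen subsets of $\Ca$ which is locally of the form $\alpha\xi\mapsto\beta\xi$. Any two non-empty clopen sets are related by a prefix map, as one sees by cutting them into the same number of cylinders. So every prefix map between proper clopen subsets extends to a prefix map $\Ca\to\Ca$.

{\em Thompson's group $V$} is the group of prefix maps $\Ca\to\Ca$. It is finitely presented, simple and of exponential growth, see \cite{CFP}. For $\alpha\perp\beta$, the {\em transposition} $(\alpha\;\beta)\in V$ exchanges $\alpha\xi$ with $\beta\xi$ and fixes all other points. If $t=(\gamma\;\delta)$, the word $t(\alpha)$ is defined in the obvious way when $\alpha$ has $\gamma$ or $\delta$ as a prefix, or when $\alpha\perp\gamma$ and $\alpha\perp\delta$.

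\begin{thm}[Bleak--Quick {\cite[Theorem 1.1]{BQ}}]\label{thmBQ}
The group $V$ is presented by the generators $s_{\alpha,\beta}=(\alpha\;\beta)$, for $\alpha\perp\beta$, and the relations
$$s_{\alpha,\beta}^2=1,\qquad s_{\alpha,\beta}=s_{\alpha0,\beta0}\,s_{\alpha1,\beta1},\qquad s_{\gamma,\delta}^{-1}\,s_{\alpha,\beta}\,s_{\gamma,\delta}=s_{t(\alpha),t(\beta)},$$
the last one being imposed, for $t=(\gamma\;\delta)$, whenever $t(\alpha)$ and $t(\beta)$ are defined.
\end{thm}

For a non-empty clopen set $U$, let $V_U$ be the subgroup of elements fixing $\Ca\setminus U$ pointwise. A prefix map $\Ca\to U$ conjugates $V$ to $V_U$. So $V_U$ is generated by finitely many transpositions of cylinders contained in $U$.

Let $\mathcal E$ be the set of prefix maps from $\Ca$ onto a {\em proper} clopen subset. We make $\mathcal E$ a graph by joining $f$ to $f'$ when their images are disjoint and do not cover $\Ca$. The group $V$ acts on this graph by composition, transitively on vertices and on edges. The stabilizer of $f$ is $V_{\Ca\setminus f(\Ca)}$.

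Given a group $G$, let $K(G)$ be the graph product of copies $G_f$ of $G$, for $f\in\mathcal E$. That is, $K(G)$ is their free product modulo the relations $[G_f,G_{f'}]=1$ for adjacent $f,f'$. We define
$$\Gamma(G)=K(G)\rtimes V .$$
This is a graph-wreath product in the sense of \cite{KM}, and $\Gamma(1)=V$. For any finite word $w$, identify $G$ with the vertex group of $e_{w00}$ and put $t=(w00\;\,w01)$. Then
\begin{equation}\label{eqpres}
\Gamma(G)=\big\langle\,G,V\;\big|\;[G,V_{\Ca\setminus w00\Ca}]=1,\ \ [G,tGt]=1\,\big\rangle .
\end{equation}
Indeed, the first relations say that the conjugate by $v\in V$ of an element of $G$ depends only on $v\circ e_{w00}$. The second ones then give all the edge relations, by transitivity.

We take $k=8$ and identify $[8]$ with the words of length $3$, the last one being $111$. This embeds $\Sym(8)$ in $V$. Let
$$H=\Gamma(G),\qquad H_0=\langle\,G_{e_{00}},\,V_{\Ca\setminus111\Ca}\,\rangle .$$

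\begin{lem}\label{lemtame}
If $G$ has a tame presentation, then $H$ has a presentation which makes $(H,H_0,8)$ a tame triple.
\end{lem}

\begin{proof}
For $r\ge3$, let $V^{(r)}$ be the group defined by those generators and relations of Theorem \ref{thmBQ} which involve only words of length at most $r$.

We claim that $V^{(r)}$ is generated by the $s_{\alpha,\beta}$ with $|\alpha|,|\beta|\le3$. Assume for instance that $|\alpha|\ge4$, and let $\gamma$ be the prefix of $\alpha$ of length $3$. Among the four words of length $2$, exactly one is comparable with $\alpha$ and at most two are comparable with $\beta$. So one of them, $\delta$, satisfies $\delta\perp\alpha$ and $\delta\perp\beta$. For $t=(\gamma\;\delta)$, the words $t(\alpha)$ and $t(\beta)$ are defined, with $|t(\alpha)|<|\alpha|$ and $|t(\beta)|\le|\beta|$. The claim follows by induction on $|\alpha|+|\beta|$.

Thus $V$ is the direct limit of a sequence of epimorphisms $V^{(r)}\to V^{(r+1)}$ of finitely generated groups. Since $V$ is finitely presented, $V=V^{(r)}$ for $r$ large. In this presentation, the generators occurring in a relator generate a cyclic or dihedral group. We take $r$ so large that the generators include generating sets of $V_{\Ca\setminus00\Ca}$ and $V_{\Ca\setminus111\Ca}$. We then add the elements of $\Sym(8)$ with their multiplication table.

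Next we add a tame presentation of $G$ and, for each of its generators $g$, a generator $g'$ with the relation $g'=tgt$, where $t=(00\;\,01)$. By (\ref{eqpres}), applied to the empty word $w$, finitely many commutation relations between generators complete this to a presentation of $H$. It is tame, because $\langle g,g',t\rangle$ is a quotient of $\Z\wr\Sym(2)$.
\end{proof}

\subsection{Circuit groups which do not depend on the grid}

\begin{prop}\label{propselfsim}
For the triple $(H,H_0,8)$ above and every non-empty finite set $\Lambda$, the circuit group $P=P(\Lambda)$ is isomorphic to $\Gamma(G)$.
\end{prop}

\begin{proof}
Choose a partition of $\Ca$ into cylinders $w_x\Ca$, for $x\in\Lambda$. We identify $(x,u)\in\Omega$ with the cylinder $w_xu\Ca$, which we call a {\em site}. This embeds $\Sym(\Omega)$ in $V$. For $I\subset\Omega$, we write $V_I$ for the subgroup supported on the union of the sites in $I$.

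\vspace{1mm}
(1) {\em A homomorphism $p:P\to\Gamma(G)$.}
Let $\iota_x:\Gamma(G)\to\Gamma(G)$ be the endomorphism which conjugates $V$ onto $V_{\Omega_x}$ by $e_{w_x}$, and sends each $G_f$ identically to $G_{e_{w_x}\circ f}$. The images of $\iota_x$ and $\iota_y$ commute for $x\neq y$. The transposition $\tau^{yz}=(w_y111\;\,w_z111)$ commutes with $\iota_x(H)$ if $x\notin\{y,z\}$, and with $\iota_x(H_0)$ for all $x$. So the formula $p(h^x)=\iota_x(h)$ and the inclusion $\Sym(\Omega)\subset V$ define a homomorphism $p$. In particular, $\Sym(\Omega)$ embeds in $P$.

Fix $o\in\Lambda$, and define $j:V_{\Omega_o}\to P$ by $j(\iota_o(v))=v^o$, for $v\in V$. Then $p\circ j$ is the inclusion, and $j$ is the identity on $\Sym(\Omega_o)$.

\vspace{1mm}
(2) {\em If $I$ is a proper subset of $\Omega_o$, then $j(V_I)$ commutes with $\Sym(\Omega\setminus I)$.}
Conjugating by $\Sym(\Omega_o)$, we may assume that $(o,111)\notin I$. Then $j(V_I)\subset(H_0)^o$ commutes with all the $\tau^{yz}$. It also commutes with $\Sym(\Omega_y)$ for $y\neq o$, and with $\Sym(\Omega_o\setminus I)$. Together, these generate $\Sym(\Omega\setminus I)$.

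\vspace{1mm}
(3) {\em Elements supported on at most four sites.}
For $|I|\le4$ and $v\in V_I$, choose $\phi\in\Sym(\Omega)$ with $\phi(I)\subset\Omega_o$ and put
$$\theta(v)=\phi^{-1}\,j(\phi v\phi^{-1})\,\phi\ \in P .$$
Any other choice has the form $\kappa\phi'\phi$, where $\kappa\in\Sym(\Omega_o)$ and $\phi'$ fixes $\phi(I)$ pointwise. By (2), $\theta(v)$ does not depend on $\phi$, and hence does not depend on $I$. The map $\theta$ is a homomorphism on each $V_I$ with $|I|\le4$.

\vspace{1mm}
(4) {\em Extension to $V$.}
Call a transposition {\em small} if each of its two cylinders is contained in a site. Any two small transpositions lie in a common $V_I$ with $|I|\le4$. For arbitrary $\alpha\perp\beta$, set
$$\hat s_{\alpha,\beta}=\prod_{|u|=n}\theta\big((\alpha u\;\,\beta u)\big),$$
where $n$ is so large that these transpositions are small. By (3), the factors are commuting involutions and the product does not depend on $n$. So the $\hat s_{\alpha,\beta}$ satisfy the first two relations of Theorem \ref{thmBQ}.

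For the third one, write $t=(\gamma\;\delta)=t_q\cdots t_1$ and $\hat s_{\gamma,\delta}=\theta(t_q)\cdots\theta(t_1)$, with the $t_i$ small. If $u$ is long enough, then $v_0=(\alpha u\;\,\beta u)$ and all its successive conjugates $v_i=t_iv_{i-1}t_i$ are small transpositions, and $v_q=(t(\alpha)u\;\,t(\beta)u)$. By (3) we have $\theta(t_i)\theta(v_{i-1})\theta(t_i)=\theta(v_i)$. Multiplying over $u$, we see that $\hat s_{\gamma,\delta}$ conjugates $\hat s_{\alpha,\beta}$ to $\hat s_{t(\alpha),t(\beta)}$.

We obtain a homomorphism $\Theta:V\to P$ equal to $\theta$ on small transpositions. These generate $V$, so $p\circ\Theta$ is the identity. Checking on generators, we also see that $\Theta$ equals $j$ on $V_{\Omega_o}$ and is the identity on $\Sym(\Omega)$.

\vspace{1mm}
(5) {\em Extension to $\Gamma(G)$.}
We use the presentation (\ref{eqpres}) with $w=w_o$, and send $G$ to the subgroup $G'=(G_{e_{00}})^o$ of $P$. The second relations in (\ref{eqpres}) already hold in $H^o$.

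For the first ones, let $I=\{(o,000),(o,001)\}$. The group $V_{\Omega\setminus I}$ is generated by $V_{\Omega_o\setminus I}$ and $\Sym(\Omega\setminus I)$, since each of its small transpositions is conjugate into the former by an element of the latter. Now $G'$ commutes with $j(V_{\Omega_o\setminus I})$ inside $H^o$. As $G'\subset(H_0)^o$, it also commutes with all the $\tau^{yz}$ and with $\Sym(\Omega_y)$ for $y\neq o$, hence with $\Sym(\Omega\setminus I)$. So $G'$ commutes with $\Theta(V_{\Omega\setminus I})$, as required.

Thus $\Theta$ extends to $\Gamma(G)$, and $p\circ\Theta$ is the identity. The image of $\Theta$ contains $H^o$ and $\Sym(\Omega)$, which generate $P$. Therefore $\Theta$ is an isomorphism.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thmgroups}]
Let $G$ be a group with a tame presentation, and let $\Gamma=\Gamma(G)$. By Lemma \ref{lemtame}, Proposition \ref{propselfsim} and Theorem \ref{thmcircuit}, for every $N\ge4$ there is a finite generating set $S$ such that $(\Gamma,S)$ is $\ell$-presented and $\Ent(\Gamma,S)\le C\frac{\log N}N$. The constants $\ell$ and $C$ depend only on $G$.

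Let $S_N$ be the ball $S^\ell$. The relations of length at most $3$ in $S_N$ express each element of $S_N$ as a word in $S$. They also imply every relator of length at most $\ell$ in $S$, as one sees by considering its prefixes. So $(\Gamma,S_N)$ is $3$-presented, and
$$\Ent(\Gamma,S_N)=\ell\cdot\Ent(\Gamma,S)\le\ell C\,\frac{\log N}{N}.$$
The choice $G=1$ gives the statement for $V$. By Lemma \ref{lemembed}, any finitely presented group embeds in a non-trivial group $G$ with a tame presentation, hence in $\Gamma(G)$. The latter is acylindrically hyperbolic by Proposition \ref{propAH}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmanifolds}]
The manifold $X$ of Proposition \ref{propmetric} depends only on $\Gamma$ and $d$. The sets $S_N$ yield metrics on $X$ with $\Ent\cdot\diam\le27\Ent(\Gamma,S_N)$, which we rescale to have diameter $1$. Their entropy is positive because $\Gamma$ has exponential growth.
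\end{proof}

\begin{proof}[Proof of Corollary \ref{corfinite}]
The standard presentation of $\Z^b$ is tame. As $V$ is perfect and transitive on $\mathcal E$, the abelianization of $\Gamma(\Z^b)$ is $\Z^b$. By the two preceding proofs, $\Gamma(\Z^b)$ is acylindrically hyperbolic and is the fundamental group of a closed $d$-manifold on which $\Ent\cdot\diam$ is arbitrarily small. It remains to rescale the metrics.
\end{proof}

\appendix

\section{Embedding in tamely presented groups}

\begin{lem}\label{lemembed}
Every finitely presented group $G_0$ embeds in a non-trivial group $G$ with a tame presentation.
\end{lem}

\begin{proof}
Take a finite, connected simplicial $2$-complex with at least two vertices and fundamental group $G_0$. Identifying all its vertices gives a complex whose fundamental group $G_1$ is the free product of $G_0$ with a non-trivial free group. The group $G_1$ has a generator $a_{uv}$ for each oriented edge, and relators $a_{uv}a_{vu}$ for each edge and $a_{uv}a_{vw}a_{wu}$ for each triangle.

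For each triangle, $a_{uv}$ and $a_{vw}$ freely generate a free group. This is shown by the homomorphism $a_{uv}\mapsto u^{-1}v$ from $G_1$ to the free group on the vertices. Likewise, $xy$ and $yz$ freely generate a free subgroup of $\langle x,y,z\,|\,x^2,y^2,z^2\rangle$. We form $G$ by amalgamating to $G_1$ one copy of the latter group for each triangle, along these free subgroups. Then $G_1$ embeds in $G$.

A presentation of $G$ is given by the relators $a_{uv}a_{vu}$ and, for each triangle, by
$$x^2=y^2=z^2=1,\qquad a_{uv}=xy,\qquad a_{vw}=yz,\qquad a_{wu}=zx,$$
the triangle relators being now redundant. The generators occurring in each of these relations generate a cyclic or dihedral group.
\end{proof}

\section{\texorpdfstring{Acylindrical hyperbolicity of $\Gamma(G)$}{Acylindrical hyperbolicity of Gamma(G)}}

Let a group $\Gamma$ act by isometries on a geodesic space $Y$, and let $g\in\Gamma$ have a quasi-isometrically embedded orbit $O=\langle g\rangle y$. The orbit is {\em strongly contracting} if the balls disjoint from $O$ have nearest point projections to $O$ of uniformly bounded diameter. The element $g$ is {\em WPD} if, for each $R$, there is $n$ such that only finitely many elements of $\Gamma$ move both $y$ and $g^ny$ by at most $R$. By \cite[Theorem H]{BBF} and \cite[Theorem 1.2]{Os}, {\em if $g$ is WPD with strongly contracting orbit, then $\Gamma$ is virtually cyclic or acylindrically hyperbolic.}

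The argument below is a version, for words, of the one based on strongly separated hyperplanes in \cite{BC}.

\begin{prop}\label{propAH}
If $G$ is non-trivial, then $\Gamma(G)$ is acylindrically hyperbolic.
\end{prop}

\begin{proof}
Let $Y$ be the Cayley graph of $K=K(G)$ with respect to $\bigcup_fG_f$, and let $|\cdot|$ be the corresponding length. The group $K\rtimes V$ acts on $Y$, with $K$ acting by left translations and $V$ by automorphisms.

We use the normal form theorem for graph products \cite{Gr}. A word in non-trivial elements of the $G_f$ (its {\em syllables}) is {\em reduced} if no two syllables from the same $G_f$ are separated only by syllables from vertices adjacent to $f$. The reduced words are exactly the geodesic ones. Two reduced words for the same element differ by exchanges of consecutive syllables from adjacent vertices.

The maps $a=e_0$ and $b=e_1$ are vertices of $\mathcal E$ whose images cover $\Ca$. So they are not adjacent, no vertex is adjacent to both, and the stabilizer of the set $\{a,b\}$ in $V$ has order $2$. Let $Q=G_a\ast G_b\le K$, and let $g=g_ag_b$ with $g_a\in G_a$ and $g_b\in G_b$ non-trivial. With the metric induced by $Y$, the group $Q$ is isometric to the set of midpoints of the edges of its Bass--Serre tree. The orbit $O=\langle g\rangle$ lies along the axis of $g$, and $|g^n|=2|n|$.

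\vspace{1mm}
(1) {\em Projection to $Q$.}
Write $x\in K$ as $x=\bar xu$, with $\bar x\in Q$ and $u$ of minimal length in $Qx$. No reduced word for $u$ begins with a syllable in $G_a\cup G_b$. Hence $|qu|=|q|+|u|$ for all $q\in Q$, that is
$$d(x,q)=|u|+d(\bar x,q)\qquad\mbox{for all }q\in Q.$$
Let $y=\bar yu'$ be a second element, and assume that $q=\bar x^{-1}\bar y$ has length at least $2$. Then $q$ has syllables in both $G_a$ and $G_b$. Since $a$ and $b$ have no common neighbour, the concatenation $u^{-1}\cdot q\cdot u'$ of reduced words is reduced. Therefore
\begin{equation}\label{eqgate}
d(x,y)=|u|+d(\bar x,\bar y)+|u'|\qquad\mbox{whenever }d(\bar x,\bar y)\ge2 .
\end{equation}

(2) {\em The orbit is strongly contracting.}
By (1), $x$ and $\bar x$ have the same nearest points in $O$. Suppose that $x$ and $y$ have nearest points in $O$ at distance more than $10$ from each other. Looking at the Bass--Serre tree, we see that $d(\bar x,\bar y)>d(\bar x,O)+2$. By (\ref{eqgate}), $d(x,y)>d(x,O)+2$. This proves strong contraction.

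\vspace{1mm}
(3) {\em The element $g$ is WPD.}
Let $R\ge1$ and $n>R+1$. Suppose that $\kappa v$, with $\kappa\in K$ and $v\in V$, moves both $1$ and $g^n$ by at most $R$. Their images are $x=\kappa$ and $y=\kappa\,v(g)^n$. By (\ref{eqgate}), we have $d(\bar x,1)\le R$ and $d(\bar y,g^n)\le R$, so $d(\bar x,\bar y)\ge2$. Thus $u^{-1}\cdot q\cdot u'$ is a reduced word for $v(g)^n$.

The reduced words for $v(g)^n$ only have syllables in $G_{v\circ a}\cup G_{v\circ b}$, whereas $q$ has syllables in both $G_a$ and $G_b$. It follows that $v$ preserves $\{a,b\}$, and then that $u\in Q$, so $\kappa\in Q$. Now $\kappa$ maps the segment $[1,v(g)^n]$ of the Bass--Serre tree to a segment whose ends are within $R$ of $1$ and $g^n$. The central edge of this segment is therefore mapped into $[1,g^n]$. Since $Q$ acts freely on the edges, there are finitely many possibilities for $\kappa$, and there are two for $v$.

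\vspace{1mm}
Finally, $\Gamma(G)$ contains $V$, so it is not virtually cyclic.
\end{proof}

\begin{thebibliography}{BCGS}
\small

\bibitem[BE1]{BE} L.~Bartholdi, A.~Erschler, {\em Growth of permutational extensions}, Invent. Math. 189 (2012).

\bibitem[BE2]{BE2} L.~Bartholdi, A.~Erschler, {\em Ordering the space of finitely generated groups}, Ann. Inst. Fourier 65 (2015).

\bibitem[BC]{BC} J.~Behrstock, R.~Charney, {\em Divergence and quasimorphisms of right-angled Artin groups}, Math. Ann. 352 (2012).

\bibitem[BCGS]{BCGS} G.~Besson, G.~Courtois, S.~Gallot, A.~Sambusetti, {\em Finiteness theorems for Gromov-hyperbolic spaces and groups}, arXiv:2109.13025.

\bibitem[BBF]{BBF} M.~Bestvina, K.~Bromberg, K.~Fujiwara, {\em Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).

\bibitem[BQ]{BQ} C.~Bleak, M.~Quick, {\em The infinite simple group $V$ of Richard J. Thompson: presentations by permutations}, Groups Geom. Dyn. 11 (2017).

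\bibitem[Br1]{Br1} R.~Brooks, {\em A relation between growth and the spectrum of the Laplacian}, Math. Z. 178 (1981).

\bibitem[Br2]{Br2} R.~Brooks, {\em The fundamental group and the spectrum of the Laplacian}, Comment. Math. Helv. 56 (1981).

\bibitem[CFP]{CFP} J.~W.~Cannon, W.~J.~Floyd, W.~R.~Parry, {\em Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996).

\bibitem[CS]{CS} F.~Cerocchi, A.~Sambusetti, {\em Entropy and finiteness of groups with acylindrical splittings}, arXiv:1711.06210.

\bibitem[DC]{DC} L.~F.~Di Cerbo, {\em A gap property for the growth of closed $3$-manifold groups}, Geom. Dedicata 143 (2009).

\bibitem[FO]{FO} S.~Ferry, B.~Okun, {\em Approximating topological metrics by Riemannian metrics}, Proc. Amer. Math. Soc. 123 (1995).

\bibitem[Gre]{Gr} E.~R.~Green, {\em Graph products of groups}, Ph.D. thesis, University of Leeds, 1990.

\bibitem[Gro]{GLP} M.~Gromov, {\em Structures m\'etriques pour les vari\'et\'es riemanniennes}, edited by J.~Lafontaine and P.~Pansu, CEDIC, Paris, 1981.

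\bibitem[KW]{KW} V.~Kapovitch, B.~Wilking, {\em Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem[KM]{KM} P.~H.~Kropholler, A.~Martino, {\em Graph-wreath products and finiteness conditions}, J. Pure Appl. Algebra 220 (2016).

\bibitem[Os]{Os} D.~Osin, {\em Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem[RTV]{RTV} L.~Rowen, M.~Teicher, U.~Vishne, {\em Coxeter covers of the symmetric groups}, J. Group Theory 8 (2005).

\bibitem[SS]{SS} R.~Sauer, E.~Schesler, {\em Non-uniform exponential growth and the decay of growth rates in growing dimensions}, arXiv:2605.30163; see also arXiv:2606.15945.

\bibitem[Se]{Se} J.-P.~Serre, {\em Trees}, Springer, 1980.

\bibitem[Wa]{Wa} J.~J.~Walsh, {\em Monotone and open mappings on manifolds. I}, Trans. Amer. Math. Soc. 209 (1975).

\bibitem[Wi]{Wi} J.~S.~Wilson, {\em On exponential growth and uniformly exponential growth for groups}, Invent. Math. 155 (2004).

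\end{thebibliography}

\end{document}
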